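\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bl}{\bm{\ell}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
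\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\mx}[1]{|#1|_{\max}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Tr}{Tr}

\title{Extremal Statistics of Gaussian Elimination with Partial Pivoting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the growth factor of Gaussian elimination with partial pivoting on an $N\times N$ Gaussian matrix has exact order $\sqrt{N/\log N}$, and we find the sharp constant in the lower bound. If a slowly diverging number of final rows is discarded, the largest entry of the upper triangular factor is $(1+o(1))\sqrt{\kappa N}$ for an explicit $\kappa=14.97\ldots$. The final rows prevent the growth factor from concentrating, and its fluctuations are not Gumbel. For Haar orthogonal matrices the order is $N/\sqrt{\log N}$. The proof applies Gram--Schmidt to the pivot rows and shows that their relevant coordinates can be replaced by independent variables, which leaves an explicit Gaussian computation.
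\end{abstract}

\noindent\emph{Keywords and phrases:} Gaussian elimination, partial pivoting, growth factor, Haar measure, extreme value statistics, large deviations, Gram--Schmidt

\tableofcontents

\section{Introduction}

\subsection{Overview.}

Gaussian elimination with partial pivoting factors an invertible $N\times N$ matrix as $PA=LU$. At the start of step $k$ it holds a Schur complement $S^{(k)}$ of size $N-k+1$, with $S^{(1)}=A$. The row of $S^{(k)}$ whose first entry has the largest modulus becomes row $k$ of $U$, and is used to eliminate the first entries of the other rows. The subject of this paper is the size of the \emph{growth factors}
\begin{equation}\label{eq:rho}
\rho(A)=\frac{\mx{U}}{\mx{A}}\qquad\text{and}\qquad \rho_W(A)=\frac{\max_k\mx{S^{(k)}}}{\mx{A}}\ \ge\ \rho(A),
\end{equation}
where $\mx{\cdot}$ is the largest modulus of an entry and arithmetic is exact. These are the two standard measures of the stability of the algorithm. Both can be as large as $2^{N-1}$ \cite{Wil}, yet they are small in practice. Finding their size for a matrix $G$ of independent standard normal entries is a problem that goes back at least to Trefethen and Schreiber \cite{TS}.

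The best known upper bound is $\sqrt N e^{C\sqrt{\log N}}$, due to Urschel \cite{Urs}. On the basis of simulations he raised the possibilities that $\rho(G)/\sqrt N$ converges to a constant and that its fluctuations are Gumbel. The following consequence of our main result determines the order of growth and decides both questions. Put
\begin{equation}\label{eq:kappa}
\kappa=\frac{1+\sigma_*}{\sigma_*^3}=14.97\ldots,\qquad\text{where $\sigma_*\in(0,1)$ solves}\quad \sigma_*+\sigma_*^2-3\log\sigma_*=3 .
\end{equation}

\begin{thm}\label{thm:intro}
The random variables
\[
\sqrt{\frac{\log N}{N}}\,\rho(G)\qquad\text{and}\qquad\sqrt{\frac{\log N}{N}}\,\rho_W(G)
\]
are tight. For the first of them, the support of every subsequential limit law has minimum $\sqrt\kappa/2=1.93\ldots$ and is unbounded above.
\end{thm}

Thus both growth factors have order $\sqrt{N/\log N}$. In particular $\rho(G)/\sqrt N\to0$ in probability, and no other normalization of $\rho(G)$ converges to a positive constant. Moreover, no centering and scaling of $\rho(G)$ has a Gumbel limit. This follows from the convergence of types theorem, because the limit laws above are nondegenerate and bounded below.

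\subsection{Previous results on growth factors of random matrices.}

Trefethen and Schreiber \cite{TS} proposed a statistical model in which each pivot is the extreme value of a normal sample. Later experiments \cite{EM,TB} pointed to growth near $\sqrt N$, and Trefethen conjectured that growth above $N^{1/2+\eps}$ has superpolynomially small probability \cite{TB}. Sankar \cite{San} proved the bound $N^{O(\log N)}$, and Huang and Tikhomirov \cite{HT} proved $N^{O(1)}$. Trefethen \cite{Tre} established his conjecture for the entry $U_{NN}$. Urschel \cite{Urs} proved it in full: for every $D$ and large $N$,
\[
\P\big(\rho(G)>\sqrt N e^{C_D\sqrt{\log N}}\big)<N^{-D}.
\]
He also noted that $\mx{U}\ge|\det G|^{1/N}$, which is of order $\sqrt N$. Spielman and Yu \cite{SY} showed that the tail of $\rho(G)$ decays at most quasi-polynomially. These results fix the exponent $1/2$ and describe rare events. Ours describe the typical size, and do not contain those tail bounds.

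For Haar orthogonal matrices, Higham, Higham and Pranesh \cite{HHP} showed that every pivoting strategy typically has growth at least about $N/(4\log N)$. They observed that partial pivoting gives significantly more. Corollary \ref{cor:haar} shows that the true order is larger by a factor $\sqrt{\log N}$.

\subsection{Previous results on Gaussian approximation via Gram--Schmidt.}

Our strategy comes from the work of Erd\H{o}s and McKenna \cite{EMc} on quadratic forms of Haar columns, which builds on Jiang \cite{Jia}. They exchange rows and columns and run Gram--Schmidt. Since the first $j$ steps involve only the first $j$ vectors, each error term is a linear form in a fresh Gaussian vector, and cancellations between these errors reduce an extremal statistic to a computation with independent Gaussians.

We follow this plan. Elimination proceeds by columns, but we orthogonalize the pivot \emph{rows}, in the order in which they are selected. Without pivoting the resulting coordinates would be independent Gaussians, as in Bartlett's decomposition. With pivoting, the rows not yet selected are Gaussian vectors conditioned to lie in a symmetric polytope. This description is due to Huang and Tikhomirov \cite{HT}, and Urschel \cite{Urs} uses log-concavity to get sub-Gaussian bounds for such vectors. Our main new step is to show that the conditioning is asymptotically invisible in every subspace of polylogarithmic dimension, even when the polytope has very small measure.

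\subsection{Organization and Notation.}

Section \ref{sec:results} states the results and reduces them to Propositions \ref{prop:undo} and \ref{prop:row}. The first, a comparison with independent variables, is proved in Section \ref{sec:undo}. The second is derived from it in Sections \ref{sec:gs} and \ref{sec:ld}.

Vectors in $\R^N$ are bold, $\|\cdot\|$ is the Euclidean or operator norm, and $\R^l\subset\R^N$ is the span of $\be_1,\dots,\be_l$. The standard Gaussian measure on a subspace $E$ is $\gamma_E$, and $\gamma=\gamma_{\R^N}$. We write $Z$ for a standard normal variable and $\Psi(t)=\P(|Z|>t)\le e^{-t^2/2}$. For step $j$ we set
\[
m_j=N-j+1,\qquad \lambda_j=\log m_j,\qquad t_j=\sqrt{2\lambda_j-6\log\lambda_j},
\]
the last only for large $m_j$. In statements about one step, the large parameter is the number $m$ of remaining rows. Such statements hold for all sufficiently large $m$, and $o(1)$ refers to $m\to\infty$, uniformly in $N$.

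\section{Results}\label{sec:results}

\subsection{Main result.}

Let $PG=LU$ be the factorization given by partial pivoting, and let $M_k=\max_l|U_{kl}|$.

\begin{thm}\label{thm:main}
Let $\kappa$ be as in \eqref{eq:kappa}.
\begin{enumerate}
\item If $k_N/N\to t\in(0,1]$ and $N-k_N\to\infty$, then
\[
\frac{1}{\sqrt N}\max_{k\le k_N}M_k\longrightarrow\sqrt{\kappa t}\qquad\text{in probability.}
\]
\item For each $\eps>0$ there are $c,C>0$ such that, for all $1\le h<N$,
\[
\P\Big(\max_{k\le N-h}M_k^2>(\kappa+\eps)N\Big)\le Ch^{-c}.
\]
\item The random variables $N^{-1/2}\max_{k\le N}\mx{S^{(k)}}$ are tight.
\end{enumerate}
\end{thm}

\begin{rem}
By part 1, for any $h_N\to\infty$ with $h_N=o(N)$,
\[
N^{-1/2}\mx{U}=\max\Big\{\sqrt\kappa,\ N^{-1/2}\max_{k>N-h_N}M_k\Big\}+o(1)\qquad\text{in probability.}
\]
So all leading-order randomness comes from the bottom right corner of $U$. We do not prove that the law of this corner converges, which is why Theorem \ref{thm:intro} refers to subsequences. For $\rho_W$ we obtain the order but no sharp constant.
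\end{rem}

\subsection{Corollaries.}

Theorem \ref{thm:intro} is one consequence of Theorem \ref{thm:main} and its proof. Here is another. Both are proved in Section \ref{sec:cor}.

\begin{cor}\label{cor:haar}
Let $\Gamma$ be Haar distributed on the orthogonal group $O(N)$. For each $\eps>0$ there are $c,C>0$ such that, for all large $N$,
\[
\P\Big(\frac{cN}{\sqrt{\log N}}\le\rho(\Gamma)\le\rho_W(\Gamma)\le\frac{CN}{\sqrt{\log N}}\Big)\ge1-\eps .
\]
\end{cor}

\subsection{Main steps in the proof of Theorem \ref{thm:main}.}

We ignore the null event that a minor vanishes or a tie occurs. Let $\bx_j$ be row $j$ of $PG$ and $\cF_j=\sigma(\bx_1,\dots,\bx_j)$. For $j\le l$ let
\[
E_{j,l}=\{\by\in\R^l:\ \by\perp\bx_1,\dots,\bx_j\}.
\]
This space has dimension $l-j$, and $\Pi_{j,l}$ denotes the orthogonal projection onto it. For $l\ge k$, let $\by_{k,l}$ be the unique vector in $\be_l+\R^{k-1}$ orthogonal to $\bx_1,\dots,\bx_{k-1}$.

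The first $k-1$ steps subtract from a remaining row $\bx$ the combination of $\bx_1,\dots,\bx_{k-1}$ that clears its first $k-1$ entries. Its entry in column $l$ thus becomes $\ip{\bx,\by_{k,l}}$. Hence step $k$ selects the remaining row that maximizes $|\ip{\bx,\bv_k}|$, where
\[
\bv_k=\by_{k,k}/\|\by_{k,k}\|,\qquad\text{and we put}\quad \xi_k=|\ip{\bx_k,\bv_k}|.
\]

We compare $\ip{\bx_j,\bv_j}$ with a Poissonized maximum of about $m_j$ Gaussians. For a small absolute constant $\beta>0$, fixed in Section \ref{sec:undo}, let $\nu_j$ be the law on $\R$ whose density with respect to $\cN(0,1)$ is proportional to
\[
\exp\big(-(m_j-2m_j^{1-\beta})\Psi(|s|)\big).
\]
It depends only on $m_j$. Since $\Psi(|Z|)$ is uniform on $[0,1]$ and $m_j\Psi(t_j)$ has order $\lambda_j^{5/2}$,
\begin{equation}\label{eq:nu}
\nu_j(|s|>t)\le2m_je^{-t^2/2},\qquad \nu_j(|s|<t_j)\le e^{-\lambda_j^2}.
\end{equation}

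\begin{prop}\label{prop:undo}
There are absolute constants $b,\beta,C>0$ and decreasing events $\cR_j\in\cF_{j-1}$, with $\P(\cR_j^c)\le Cm_j^{-47}$, such that the following hold on $\cR_j$.
\begin{enumerate}[label=(\roman*)]
\item For all $i<l\le j$,
\begin{equation}\label{eq:regular}
\xi_i\ge t_i\qquad\text{and}\qquad\|\Pi_{l-1,l+1}\bv_i\|\le\Big(2+\frac{l-i}{\lambda_i}\Big)^{-b}.
\end{equation}
\item Let $\bv_j,\bu_1,\dots,\bu_d$ be orthonormal and $\cF_{j-1}$-measurable, with $d\le\lambda_j^{19}$. Given $\cF_{j-1}$, the coordinates of $\bx_j$ along these vectors have density at most $1+5m_j^{-\beta}$ with respect to $\nu_j\otimes\cN(0,\Id_d)$.
\item Suppose also that $\|\Pi_{j-1,j+1}\bv_i\|\le1/8$ for all $i<j$. Given $\cF_{j-1}$, the density of $\Pi_{j-1,j+1}\bx_j$ with respect to $\gamma_{E_{j-1,j+1}}$ is at least $m_j/6$ at every $\bz$ with $\ip{\bz,\bv_j}^2\ge2\lambda_j$ and $\|\bz\|^2\le8\lambda_j$.
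\end{enumerate}
\end{prop}

Let $\bl_k$ be row $k$ of $L^{-1}$. It is measurable with respect to the $\sigma$-field $\cG_k\subset\cF_k$ generated by the leading $k\times k$ block of $PG$. The first $k$ pivot choices use only the first $k$ columns of $G$. This gives the standard fact (see, e.g., \cite{SY,Tre}) that
\begin{equation}\label{eq:fresh}
\text{given the first $k$ columns of $G$, the entries $U_{kl}$, $l>k$, are i.i.d.\ $\cN(0,\|\bl_k\|^2)$.}
\end{equation}
We therefore need the large deviations of
\[
X_k=2\lambda_k\|\bl_k\|^2/k.
\]
Write $x\ge2$ uniquely as $x=(1+\sigma)/\sigma^3$ with $\sigma\in(0,1]$, and set
\begin{equation}\label{eq:I}
I(x)=\sigma+\sigma^2-2-3\log\sigma,\qquad a(x)=1-\sigma^2 .
\end{equation}
Set $I=a=0$ on $[0,2]$. Differentiation gives $xI'(x)=a(x)\in[0,1)$, and \eqref{eq:kappa} says that $I(\kappa)=1$. Finally, let $R_k=\lceil\lambda_k^{15}\rceil$.

\begin{prop}\label{prop:row}
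Let $m=m_k$. In (b)--(d) assume $k>R_k$.
\begin{enumerate}[label=(\alph*)]
\item $\P\big(\mx{S^{(k)}}^2>C\max(k,R_k)\big)\le m^{-2}$ for an absolute constant $C$.
\item $\P(U_{kk}^2\ge\kappa k)\le m^{-3/2}$.
\item $\P(X_k\ge x)\le m^{-I(x)+o(1)}$ for each fixed $x$ with $I(x)\le3$.
\item For each $x<\kappa$ there is $c>0$ such that $\P(X_k\ge x\mid\cG_{k-R_k-1})\ge m^{-1+c}$ with probability at least $1-Cm^{-7}$.
\end{enumerate}
\end{prop}

We will twice use the following consequence of a tail bound as in (c). If $X\ge0$ satisfies that bound and is independent of $Z$, then for fixed $y>0$ and closed $F\subset[0,\infty)$,
\begin{equation}\label{eq:grid}
\P\big(X\in F,\ XZ^2\ge2y\log m\big)\le m^{-\min\{3,\ \inf_{x\in F}(I(x)+y/x)\}+o(1)}.
\end{equation}
Indeed, the ranges $X\le y/3$ and $I(X)\ge3$ contribute at most $m^{-3+o(1)}$. The rest of $F$ is covered by finitely many arbitrarily short intervals $[x_1,x_2]$, each contributing at most $m^{-I(x_1)-y/x_2+o(1)}$.

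\begin{lem}\label{lem:record}
Fix $x<\kappa$ and $\delta>0$. Let $\mathcal K$ be an interval of at least $\delta m$ indices $k$, each with $m\le m_k\le2m$ and $k>R_k$. Then $\max_{k\in\mathcal K}X_k\ge x$ with probability $1-o(1)$.
\end{lem}

\begin{proof}
Take $m^{1-o(1)}$ indices in $\mathcal K$ with spacing $\lceil\log^{15}(2m)\rceil+1$. For each chosen $k$, the variables $X_{k'}$ at earlier chosen indices are $\cG_{k-R_k-1}$-measurable. By Proposition \ref{prop:row}(d) and successive conditioning, all chosen $X_k$ are below $x$ with probability at most $Cm^{-6}+(1-(2m)^{-1+c})^{m^{1-o(1)}}=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\eps\in(0,1)$. We claim that for some $c,C>0$ and all $k$,
\begin{equation}\label{eq:rowbound}
\P(M_k^2>\kappa k+\eps N)\le Cm_k^{-1-c}.
\end{equation}
We may assume that $m=m_k$ is large. For $k\le R_k$ the claim follows from Proposition \ref{prop:row}(a). For $k>R_k$, part (b) handles the diagonal entry. Put $x_1=\kappa+\eps/2$ and $y=\kappa+\eps$. By (c), $\P(X_k>x_1)\le m^{-1-c}$. The function $I(x)+y/x$ decreases on $(0,x_1]$, and its value at $x_1$ exceeds $2$. By \eqref{eq:fresh} and \eqref{eq:grid}, therefore,
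\[
\P(X_k\le x_1,\ U_{kl}^2\ge yk)\le m^{-2-c}\qquad\text{for each }l>k.
\]
Summing over $l$ proves \eqref{eq:rowbound}. Summing \eqref{eq:rowbound} over $k$ proves part 2 and the upper bound in part 1.

For the lower bound, fix $x<\kappa$ and $\delta<t/2$, and let $m=m_{k_N}$ and $\mathcal K=[k_N-\delta m,k_N]$. By \eqref{eq:fresh}, the inequality $M_k^2\ge(1-\delta)kX_k$ fails with probability
\[
\big(1-\Psi(\sqrt{2(1-\delta)\lambda_k})\big)^{m_k-1}\le\exp(-m_k^{\delta/2}).
\]
So with probability $1-o(1)$ it holds for all $k\in\mathcal K$. Lemma \ref{lem:record} then gives $\max_{k\le k_N}M_k^2\ge(1-\delta)(k_N-\delta N)x$ with probability $1-o(1)$. Let $\delta\to0$ and $x\to\kappa$.

For part 3, Proposition \ref{prop:row}(a) gives $\mx{S^{(k)}}\le C\sqrt N$ for all $k$ with $m_k\ge h$, except with probability $O(1/h)$. Each later step at most doubles the largest entry, so on this event $\max_k\mx{S^{(k)}}\le C2^h\sqrt N$.
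\end{proof}

\subsection{Proofs of Theorem \ref{thm:intro} and Corollary \ref{cor:haar}.}\label{sec:cor}

Every row of $S^{(k)}$, padded with zeros, equals $\bl^TG$ for an \emph{elimination vector} $\bl$ determined by the first $k-1$ columns of $G$. Let $\ell_{\max}$ be the largest norm of an elimination vector over all steps. Given the first $N-1$ columns, some entry in the last column of some $S^{(k)}$ is $\cN(0,\ell_{\max}^2)$. Part 3 of Theorem \ref{thm:main} thus implies that
\begin{equation}\label{eq:lmax}
\ell_{\max}/\sqrt N\quad\text{is tight.}
\end{equation}
In the other direction, Lemma \ref{lem:record} with $x=2$ gives
\begin{equation}\label{eq:lmin}
\lim_{h\to\infty}\liminf_{N\to\infty}\ \P\Big(\|\bl_k\|^2\ge\frac{N}{2\log(2h)}\text{ for some $k$ with }h\le m_k\le2h\Big)=1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Since $\mx{G}/\sqrt{\log N}\to2$ in probability, Theorem \ref{thm:main} gives tightness and shows that limit laws are supported in $[\sqrt\kappa/2,\infty)$.

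The event in \eqref{eq:lmin} is determined by the first $N-1$ columns, and given these, $U_{kN}$ is $\cN(0,\|\bl_k\|^2)$. Fixing a large $h$, we get $\liminf_N\P(\mx U\ge s\sqrt N)>0$ for every $s$. So the support is unbounded.

It remains to show that $\liminf_N\P(\mx U^2\le(\kappa+\eps)N)>0$ for every $\eps>0$. Let $\mathcal A$ be the event that $M_k^2\le(\kappa+\eps)N$ for all $k\le N-h$. Let $\mathcal B$ be the event that the elimination vectors of $S=S^{(N-h+1)}$ have norm at most $K\sqrt N$. By Theorem \ref{thm:main} and \eqref{eq:lmax}, we can fix $h,K$ so that $\P(\mathcal A\cap\mathcal B)\ge1/2$ for all large $N$.

Condition on the first $N-h$ columns, which determine $\mathcal B$. As a set of values of the remaining entries, $\mathcal A$ is symmetric and convex, possibly empty. The $h^2$ entries of $S$ are linear forms in these entries. Apply \v{S}id\'ak's inequality, which is \eqref{eq:sidak} below with $\xi=\infty$, once for each form. This gives
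\[
\P\big(\mathcal A,\ \mx S\le2^{-h}\sqrt N\big)\ge\tfrac12\,\P\big(|Z|\le2^{-h}/K\big)^{h^2}.
\]
On this event the last $h$ rows of $U$ are bounded by $\sqrt N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:haar}]
Obtain $\Gamma$ by Gram--Schmidt from the columns of $G$, so that $\Gamma=GV$ with $V$ upper triangular. Then $P\Gamma=L(UV)$. The subdiagonal entries of $L$ have modulus less than one, so this is the factorization of $\Gamma$ produced by partial pivoting, and the elimination vectors are unchanged.

A row $\bl^T\Gamma$ has norm $\|\bl\|$, so no entry arising in the elimination exceeds $\ell_{\max}$. Row $k$ of $UV$ has norm $\|\bl_k\|$ and at most $m_k$ nonzero entries, so one of them has modulus at least $\|\bl_k\|/\sqrt{m_k}$. Now use \eqref{eq:lmax}, \eqref{eq:lmin}, and Jiang's theorem \cite{Jia} that $\sqrt{N/\log N}\,\mx\Gamma\to2$ in probability.
\end{proof}

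\section{Undoing Pivoting: Proof of Proposition \ref{prop:undo}}\label{sec:undo}

The proof is a bootstrap. If the earlier directions $\bv_i$ are weakly correlated, then the remaining rows look Gaussian in small subspaces. In that case each new pivot row is unlikely to be orthogonal to a prescribed direction, so Gram--Schmidt steadily shrinks the projections of the $\bv_i$. This keeps the directions weakly correlated.

\subsection{Preliminaries.}

Fix $b\in(0,1/2]$ so small that
\begin{equation}\label{eq:b}
\max\Big\{\frac1{200\tau},\ \frac{\log\tau-11}{1600}\Big\}\ge2b\log\tau\qquad\text{for all }\tau\ge2,
\end{equation}
and put $\theta=2^{-b/2}\in(1/2,1)$. We will choose $\beta$ small in terms of $b$, and then a large constant $m_*$. \emph{Define} $\cR_j$ as the event that $m_j\ge m_*$ and \eqref{eq:regular} holds for all $i<l\le j$. These events decrease, $\cR_j\in\cF_{j-1}$, and (i) holds by definition.

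Let
\[
K_j=\{\bx:\ |\ip{\bx,\bv_i}|\le\xi_i\text{ for all }i<j\},\qquad\mu_j=\gamma(\,\cdot\mid K_j).
\]
A specified list of $j-1$ rows of $G$ gives the first $j-1$ pivots exactly when a condition on those rows alone holds and all other rows lie in $K_j$. Hence, as in \cite{HT}, given $\cF_{j-1}$ the $m_j$ remaining rows, in their original order, are i.i.d.\ with law $\mu_j$.

Let $\bg$ be standard Gaussian in a Euclidean space, $K$ a symmetric convex set, and $\|\bu\|\le1$. We need the following form of \v{S}id\'ak's inequality \cite{Sid}: for $0<s\le\xi\le\infty$,
\begin{equation}\label{eq:sidak}
\P(\bg\in K,\ |\ip{\bg,\bu}|\le s)\ \ge\ \P(\bg\in K,\ |\ip{\bg,\bu}|\le\xi)\ \P\big(|Z|\le s\bigm||Z|\le\xi\big).
\end{equation}
To check it, recall that marginals of log-concave functions are log-concave \cite{Pre}. For $\bu\ne0$, the measure $\P(\bg\in K,\ip{\bg,\bu}\in\cdot\,)$ therefore has an even log-concave density with respect to $\cN(0,\|\bu\|^2)$, and so also with respect to $\cN(0,1)$. Such a density decreases on $[0,\infty)$, which gives \eqref{eq:sidak}.

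In particular,
\begin{equation}\label{eq:subg}
\mu_j(|\ip{\bx,\bu}|>t)\le\Psi(t)\qquad\text{for unit vectors }\bu .
\end{equation}
By symmetry, $\int e^{\ip{\bx,\bu}}d\mu_j\le e^{\|\bu\|^2/2}$ for all $\bu$. For a projection $\Pi$ of rank $d$, averaging over $\bu=\Pi\bg/\sqrt2$ gives $\int e^{\|\Pi\bx\|^2/4}d\mu_j\le2^{d/2}$. Markov's inequality and a union bound over the remaining rows and over $l$ yield
\begin{equation}\label{eq:length}
\P\big(\|\Pi_{j-1,l}\bx_j\|^2>200(l-j+1+\lambda_j)\text{ for some }l\ge j\big)\le m_j^{-48}.
\end{equation}

\subsection{Marginals of the remaining rows.}

\begin{lem}\label{lem:flat}
Suppose $\cR_j$ holds, and write $m=m_j$, $\lambda=\lambda_j$. Let $E$ be a subspace of dimension at most $\lambda^{20}$, and let $f_E$ be the density, with respect to $\gamma_E$, of the projection of $\mu_j$ onto $E$. Then $f_E\le1+m^{-\beta}$ everywhere, and $f_E\ge1-m^{-\beta}$ on
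\[
D_E=\{\bz\in E:\ \|\bz\|\le\lambda^{20},\ |\ip{\bz,\bv_i}|\le\theta t_i\text{ for all }i<j\}.
\]
\end{lem}

\begin{proof}
Divide the indices $i<j$ into blocks $\mathcal I_n=\{i<j:n\le m_i<2n\}$, for $n=m,2m,4m,\dots$. For $i<l$ in $\mathcal I_n$ we have $\bv_l\in E_{l-1,l+1}$, so \eqref{eq:regular} gives $|\ip{\bv_i,\bv_l}|\le(\log(2n)/(l-i))^b$. Hence, for $J\subset\mathcal I_n$ and a unit vector $\bu$,
\begin{equation}\label{eq:gram}
\Big(\sum_{i\in J}|\ip{\bu,\bv_i}|\Big)^2\le\sum_{i,l\in J}|\ip{\bv_i,\bv_l}|\le C|J|^{2-b}\log n .
\end{equation}
It follows that
\begin{equation}\label{eq:count}
\#\{i\in\mathcal I_n:\ |\ip{\bu,\bv_i}|\ge(\log n)^{-21}\}\le(\log n)^{C/b}=n^{o(1)}.
\end{equation}

We have $f_E(\bz)=\gamma_{E^\perp}\{\by:\by+\bz\in K_j\}/\gamma(K_j)$. This function is even and log-concave, so $\max f_E=f_E(0)\ge1$. Let $\bz\in D_E$ and $\delta_i=|\ip{\bz,\bv_i}|$. The section of $K_j$ at $\bz$ contains
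\[
\{\by\in E^\perp:\ |\ip{\by,\bv_i}|\le\xi_i-\delta_i\text{ for all }i<j\}.
\]
Start from the section at $0$ and narrow its slabs one at a time, using \eqref{eq:sidak}. Since $\xi_i\ge t_i$, we obtain
\[
f_E(\bz)\ge f_E(0)\Big(1-\sum_{i<j}p_i\Big),\qquad p_i=\P\big(|Z|>\xi_i-\delta_i\bigm||Z|\le\xi_i\big)\le\delta_ie^{-(t_i-\delta_i)^2/2}.
\]
If $\delta_i\le1/t_i$, then $p_i\le e\,\delta_i\lambda_i^3/m_i$. By \eqref{eq:gram}, such indices in $\mathcal I_n$ contribute at most $n^{-b/2+o(1)}$ to the sum. By \eqref{eq:count} there are at most $n^{o(1)}$ other indices in $\mathcal I_n$, and each has $p_i\le t_ie^{-(1-\theta)^2t_i^2/2}=n^{-(1-\theta)^2+o(1)}$. Summing over the blocks, we get for small $\beta$
\[
f_E(\bz)\ge(1-m^{-2\beta})f_E(0)\qquad\text{on }D_E .
\]
This proves the lower bound.

Next we estimate $\gamma_E(D_E^c)$. The norm condition fails with probability at most $m^{-1}$. If the projection of $\bv_i$ onto $E$ has norm at most $1/4$, the $i$th condition fails with probability at most $\Psi(2t_i)\le m_i^{-3}$. Applying \eqref{eq:count} to an orthonormal basis of $E$ shows that $\mathcal I_n$ contains at most $n^{o(1)}$ other indices. For each of them the failure probability is at most $\Psi(t_i/2)\le n^{-1/4+o(1)}$. Altogether $\gamma_E(D_E^c)\le m^{-1/5}$. Therefore
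\[
1\ge\int_{D_E}f_E\,d\gamma_E\ge f_E(0)(1-m^{-2\beta})(1-m^{-1/5}),
\]
which proves the upper bound.
\end{proof}

\subsection{Proofs of (ii) and (iii).}

Work on $\cR_j$, given $\cF_{j-1}$, with $m=m_j$. Let $F(s)=\mu_j(|\ip{\bx,\bv_j}|\le s)$. If $\bv_j\in E$, the projection of the selected row $\bx_j$ onto $E$ has density
\begin{equation}\label{eq:density}
m\,F(|\ip{\bz,\bv_j}|)^{m-1}f_E(\bz)
\end{equation}
with respect to $\gamma_E$.

Let $t^+=t_j/\theta$. For $i<j$ we have $|\ip{\bv_i,\bv_j}|\le\theta^2$ and $t_j\le t_i$. So the lower bound in Lemma \ref{lem:flat}, for the line spanned by $\bv_j$, applies at $s\bv_j$ whenever $|s|\le t^+$. Thus for all $s\ge0$,
\[
1-F(s)\ge(1-m^{-\beta})\Psi(s)-\Psi(t^+).
\]
Here $m\Psi(t^+)\le m^{1-2^b+o(1)}\le m^{-\beta}$ if $\beta$ is small. Put $\widetilde m=m-2m^{1-\beta}$. By the upper bound in Lemma \ref{lem:flat}, the density \eqref{eq:density} is at most
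\[
m(1+m^{-\beta})e^{m^{-\beta}}\exp\big(-\widetilde m\Psi(|\ip{\bz,\bv_j}|)\big).
\]
The density of $\nu_j$ at $s$ is at least $\widetilde m\exp(-\widetilde m\Psi(|s|))$, and (ii) follows.

The points $\bz$ in (iii) belong to $D_E$ for $E=E_{j-1,j+1}$, so $f_E(\bz)\ge1/2$. By \eqref{eq:subg}, they also satisfy $F(|\ip{\bz,\bv_j}|)^{m-1}\ge(1-1/m)^{m-1}\ge1/e$. This proves (iii).

\subsection{Closing the bootstrap.}

It remains to bound $\P(\cR_j^c)$. We first show that on $\cR_j$, every $\cF_{j-1}$-measurable unit vector $\bu$ satisfies
\begin{equation}\label{eq:nondeg}
\P\big(|\ip{\bx_j,\bu}|\ge1/2\bigm|\cF_{j-1}\big)\ge1/2 .
\end{equation}
Let $\psi$ be the angle between $\bu$ and $\bv_j$. The function $\P(|s\cos\psi+Z\sin\psi|<1/2)$ decreases in $|s|$, whereas the density of $\nu_j$ increases in $|s|$. So the $\nu_j$-average of this function is at most its Gaussian average, which is $\P(|Z|<1/2)<0.4$. Now (ii) gives \eqref{eq:nondeg}.

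Fix $i<l$ with $m_l\ge m_*$. For $i-1\le j<l$ put $W_j=\|\Pi_{j,l+1}\bv_i\|^2$, so that $W_{i-1}=1$. For $i\le j<l$ let $\bu_j$ be the unit vector along $\Pi_{j-1,l+1}\bv_i$, or $\bv_j$ if this projection vanishes. The space $E_{j,l+1}$ is the orthogonal complement of $\Pi_{j-1,l+1}\bx_j$ in $E_{j-1,l+1}$. Hence
\begin{equation}\label{eq:W}
W_j=W_{j-1}\Big(1-\frac{\ip{\bx_j,\bu_j}^2}{\|\Pi_{j-1,l+1}\bx_j\|^2}\Big).
\end{equation}
Let $\chi_j=0$ if $\cR_j$ holds and $|\ip{\bx_j,\bu_j}|<1/2$, and let $\chi_j=1$ otherwise. Put $c_j=(l-j+2+\lambda_i)^{-1}$ and $\tau=2+(l-i)/\lambda_i$. Summing over $i\le j<l$, we have $\sum c_j\ge\log\tau-1$ and $\sum c_j^2\le1/\lambda_i$. By \eqref{eq:nondeg} and the Azuma--Hoeffding inequality,
\begin{equation}\label{eq:azuma}
\P\Big(\sum_{j=i}^{l-1}c_j\chi_j<\frac{\log\tau-11}{2}\Big)\le\exp(-2\cdot5^2\lambda_i)=m_i^{-50}.
\end{equation}

Call an index $i$ \emph{bad} if one of the following occurs: $\cR_i$ holds and $\xi_i<t_i$; the event in \eqref{eq:length} occurs with $j=i$; or the event in \eqref{eq:azuma} occurs for some $l$. By (ii), \eqref{eq:nu}, \eqref{eq:length} and \eqref{eq:azuma}, this has probability at most $Cm_i^{-48}$.

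Suppose that $m_l\ge m_*$, that $\cR_{l-1}$ holds, and that no index below $l$ is bad. Then $\xi_i\ge t_i$ for all $i<l$. Keeping only the factor $j=i$ in \eqref{eq:W}, for which $\bu_i=\bv_i$, gives
\[
-\log W_{l-1}\ge\frac{t_i^2}{200(l-i+2+\lambda_i)}\ge\frac1{200\tau}.
\]
Keeping all factors gives
\[
-\log W_{l-1}\ge\frac1{800}\sum_{j=i}^{l-1}c_j\chi_j\ge\frac{\log\tau-11}{1600}.
\]
By \eqref{eq:b}, $W_{l-1}\le\tau^{-2b}$. This holds for every $i<l$, so $\cR_l$ holds. By induction, when $m_j\ge m_*$ the event $\cR_j$ can fail only if some $i<j$ is bad. Thus $\P(\cR_j^c)\le Cm_j^{-47}$. For $m_j<m_*$ this bound is trivial after enlarging $C$. \qed

\section{Gaussian Computations: Gram--Schmidt on the Pivot Rows}\label{sec:gs}

For the rest of the paper fix $k$, and write $m=m_k$, $\lambda=\lambda_k$, $p=2\lambda$ and $R=R_k$. For a step $j<k$ we write $r=k-j$, so that $m_j=m+r$.

\subsection{The recursion.}

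Let $T_j=\|\Pi_{j-1,k-1}\bx_j\|$ and $\bq_j=\Pi_{j-1,k-1}\bx_j/T_j$. The vectors $\bq_1,\dots,\bq_{k-1}$ are the Gram--Schmidt orthonormalization of the pivot rows truncated to $\R^{k-1}$. For $\alpha\in\R^2$ define
\begin{equation}\label{eq:w}
\bw_0(\alpha)=\alpha_1\be_k+\alpha_2\be_{k+1},\qquad\bw_j(\alpha)=\bw_{j-1}(\alpha)-\frac{\ip{\bx_j,\bw_{j-1}(\alpha)}}{T_j}\,\bq_j .
\end{equation}
By induction, $\bw_j(\alpha)$ is orthogonal to $\bx_1,\dots,\bx_j$ and to $E_{j,k-1}$. In particular $\bw_{k-1}(\alpha)=\alpha_1\by_{k,k}+\alpha_2\by_{k,k+1}$. Define symmetric $2\times2$ matrices $H_j$ by $\alpha^TH_j\alpha=\|\bw_j(\alpha)\|^2$. Since $\bq_j\perp\bw_{j-1}(\alpha)$, step $j$ increases this quadratic form by $\ip{\bx_j,\bw_{j-1}(\alpha)}^2/T_j^2$.

Fix an orthonormal basis $(\alpha,\alpha')$ of $\R^2$. Let $g_j,g_j'$ be the coordinates of $\bx_j$ along the orthonormalization of $\bw_{j-1}(\alpha),\bw_{j-1}(\alpha')$. In this basis, write
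\[
H_j=\begin{pmatrix}A_j&A_jD_j\\A_jD_j&B_j+A_jD_j^2\end{pmatrix}.
\]
The inner products of $\bx_j$ with $\bw_{j-1}(\alpha)$ and $\bw_{j-1}(\alpha')$ are $\sqrt{A_{j-1}}\,g_j$ and $D_{j-1}\sqrt{A_{j-1}}\,g_j+\sqrt{B_{j-1}}\,g_j'$. Substituting these gives
\begin{equation}\label{eq:rec}
\frac{A_j}{A_{j-1}}=1+\frac{g_j^2}{T_j^2},\qquad\frac{B_j}{B_{j-1}}=1+\frac{g_j'^2}{T_j^2+g_j^2},\qquad D_j-D_{j-1}=\sqrt{\frac{B_{j-1}}{A_{j-1}}}\ \frac{g_jg_j'}{T_j^2+g_j^2}.
\end{equation}
We call step $j$ \emph{far} if $r>R$, and \emph{near} otherwise.

\subsection{Far steps.}

The far steps act almost deterministically.

\begin{lem}\label{lem:far}
Let $k>R$ and $j_0=k-R-1$. With probability at least $1-Cm^{-47}$,
\begin{equation}\label{eq:far}
\big\|(R/k)H_{j_0}-\Id\big\|\le C/\lambda .
\end{equation}
\end{lem}

\begin{proof}
For a far step, $r\ge\lambda_j^{14}$. Split the orthogonal complement of $\bv_j$ in $E_{j-1,k-1}$ into orthogonal $\cF_{j-1}$-measurable blocks, with dimensions between $\lambda_j^{11}$ and $3\lambda_j^{11}$. Apply Proposition \ref{prop:undo}(ii) to each block, with the bound $\P(|\chi_d^2/d-1|>s)\le2e^{-ds^2/8}$ at $s=\lambda_j^{-4}$. Apply it also to $\xi_j$ and $g_j$. On $\cR_j$, outside an event of probability $Cm_je^{-\lambda_j^2/2}$, we get
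\[
\xi_j^2\le\lambda_j^2,\qquad g_j^2\le\lambda_j^2,\qquad T_j^2=r\big(1+O(\lambda_j^{-4})\big).
\]
Let $Y_j=\min(g_j^2,\lambda_j^2)$ on $\cR_j$, and $Y_j=1$ otherwise. Since $\sum_r1/(r\log^2(m+r))=O(1/\lambda)$, the recursion \eqref{eq:rec} shows that, with probability at least $1-Cm^{-47}$,
\[
\log A_{j_0}=\sum_{j\le j_0}\frac{Y_j}{r}+O(1/\lambda).
\]
A density bound $1+\eps$ implies total variation distance at most $\eps$, so $\E[Y_j\mid\cF_{j-1}]=1+O(\lambda_j^{-2})$. Also $\sum_{j\le j_0}\lambda_j^4/r^2\le CR^{-5/7}\le\lambda^{-10}$. By the Azuma--Hoeffding inequality, outside an event of probability $2e^{-\lambda^8}$,
\[
\sum_{j\le j_0}\frac{Y_j}r=\sum_{r=R+1}^{k-1}\frac1r+O(1/\lambda)=\log(k/R)+O(1/\lambda).
\]
This estimates $A_{j_0}=\alpha^TH_{j_0}\alpha$. Take $\alpha=(1,0)$, $(0,1)$ and $(1,1)/\sqrt2$ to conclude.
\end{proof}

\subsection{Near steps.}

For a near step, let $\omega_r\in\R^{r+2}$ list the coordinates of $\bx_j$ in an $\cF_{j-1}$-measurable orthonormal basis of $E_{j-1,k-1}$ starting with $\bv_j$, followed by $g_j,g_j'$. On $\cR_j$, its conditional density with respect to
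\[
\pi_r=\nu_{k-r}\otimes\cN(0,\Id_{r+1})
\]
is at most $1+5m^{-\beta}$. The law $\pi_r$ depends only on $m$ and $r$, so it makes sense for all $r\le R$. We regard $\xi,T,g,g'$ as functions of $\omega_r$. Under $\pi_r$ we have $T^2=\xi^2+\chi^2_{r-1}$, and $\xi,\chi^2_{r-1},g,g'$ are independent.

Fix $a,a'<1$, put $\Lambda(a)=a+(1-a)\log(1-a)$, and define
\[
\Theta_r=a\lambda\log\Big(1+\frac{g^2}{T^2}\Big)+a'\lambda\log\Big(1+\frac{g'^2}{T^2+g^2}\Big),\qquad\Theta_r^0=\lambda\,\frac{ag^2+a'g'^2}{p+r}.
\]

\begin{lem}\label{lem:mgf}
Both $\prod_{r=1}^R\E_{\pi_r}[e^{\Theta_r^0}]$ and $\prod_{r=1}^R\E_{\pi_r}[e^{\Theta_r}\one_{\xi\ge t_k}]$ are equal to
\[
(R/p)^{(a+a')\lambda}\,m^{\Lambda(a)+\Lambda(a')+o(1)}.
\]
\end{lem}

\begin{proof}
For the first product, the contribution of $g$ to the logarithm is
\[
-\frac12\sum_{r=1}^R\log\Big(1-\frac{ap}{p+r}\Big)=-\lambda\int_1^{1+R/p}\log\Big(1-\frac as\Big)ds+O(1)=\lambda\big(a\log(R/p)+\Lambda(a)\big)+O(1),
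\]
and similarly for $g'$.

For the second, let
\begin{align*}
\Delta_r&=\Big|\log\Big(1+\frac{g^2}{T^2}\Big)-\frac{g^2}{p+r}\Big|+\Big|\log\Big(1+\frac{g'^2}{T^2+g^2}\Big)-\frac{g'^2}{p+r}\Big|\\
&\le\frac{(g^2+g'^2)^2}{T^4}+\frac{(g^2+g'^2)\,|T^2-p-r|}{T^2(p+r)}.
\end{align*}
Fix $s\ge1$ and restrict to $\{\xi\ge t_k\}$. By \eqref{eq:nu}, $\xi^2-p$ has $L^s$ norm $O(\log\lambda)$, so $T^2-p-r$ has $L^s$ norm $O(\sqrt{p+r})$. The variable $(p+r)/T^2$ has bounded $L^s$ norm, because $T^2\ge p/2+\chi_{r-1}^2$ and $\P(\chi^2_{r-1}<(r-1)/2)\le Ce^{-cr}$. Consequently
\begin{equation}\label{eq:Delta}
\|\Delta_r\one_{\xi\ge t_k}\|_{L^s}\le C_s(p+r)^{-3/2}.
\end{equation}
The same proof works if $g,g'$ are given any bounded variances.

Choose $a_*$ with $\max(a,a',0)<a_*<1$. On $\{\xi\ge t_k\}$, both $\Theta_r$ and $\Theta_r^0$ are at most $a_*(g^2+g'^2)/2$, whose exponential lies in $L^{s}$ for some $s>1$. H\"older's inequality, \eqref{eq:Delta} and \eqref{eq:nu} give
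\[
\big|\E_{\pi_r}[e^{\Theta_r}\one_{\xi\ge t_k}]-\E_{\pi_r}[e^{\Theta_r^0}]\big|\le C\lambda(p+r)^{-3/2}+Ce^{-\lambda^2}.
\]
These errors are uniformly $o(1)$ and sum to $O(\sqrt\lambda)$, while $\E_{\pi_r}[e^{\Theta_r^0}]$ is bounded below by a positive constant. So the two products differ by a factor $m^{o(1)}$.
\end{proof}

On $\cR_k$ we have $\xi_j\ge t_k$ for all $j<k$, and $(1+5m^{-\beta})^R\le2$. Successive conditioning therefore gives, for $k>R$,
\begin{equation}\label{eq:moment}
\E\Big[\Big(\frac{pA_{k-1}}{RA_{j_0}}\Big)^{a\lambda}\Big(\frac{pB_{k-1}}{RB_{j_0}}\Big)^{a'\lambda}\one_{\cR_k}\Bigm|\cF_{j_0}\Big]\le m^{\Lambda(a)+\Lambda(a')+o(1)}.
\end{equation}
For $k\le R$ and $a,a'\ge0$, the same bound holds with $j_0=0$, because each unused factor in Lemma \ref{lem:mgf} is at least $1-e^{-\lambda^2}$.

\begin{proof}[Proof of Proposition \ref{prop:row}(a)]
In the standard basis, $A_{k-1}=\|\by_{k,k}\|^2$. Use \eqref{eq:moment} with $(a,a')=(1/2,0)$, noting that $\Lambda(1/2)<1/5$, and use Lemma \ref{lem:far} if $k>R$. We obtain
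\[
\P\big(p\|\by_{k,k}\|^2>e^{12}\max(k,R)\big)\le m^{-5}.
\]
Exchanging columns $k$ and $l$ of $G$ shows that $\|\by_{k,l}\|$ has the same law as $\|\by_{k,k}\|$. By \eqref{eq:subg}, a given remaining row $\bx$ satisfies $\ip{\bx,\by_{k,l}}^2>6p\|\by_{k,l}\|^2$ with probability at most $m^{-6}$. A union bound over the $m$ columns and the $m^2$ entries finishes the proof.
\end{proof}

\section{Gaussian Computations: Large Deviations}\label{sec:ld}

Assume now that $k>R$. Let $\Omega\in\cF_{j_0}$ be the event that \eqref{eq:far} holds and $\P(\cR_k^c\mid\cF_{j_0})\le m^{-20}$. By Lemma \ref{lem:far} and Markov's inequality, $\P(\Omega^c)\le Cm^{-27}$. Write $\P_0=\P(\,\cdot\mid\cF_{j_0})$.

Let $\widehat H=(p/k)H_{k-1}$. Let $\sqrt p\,(\eta_1,\eta_2)$ be the coordinates of $\bx_k$ along the orthonormalization of $\by_{k,k},\by_{k,k+1}$. We parametrize positive definite matrices by
\[
H=V^TV,\qquad V=\begin{pmatrix}s&u\delta\\0&\delta\end{pmatrix},\qquad s,\delta>0,\quad u\in\R .
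\]
In terms of the parameters of $\widehat H$,
\begin{equation}\label{eq:U}
U_{kk}=\sqrt k\,s\eta_1,\qquad U_{k,k+1}=\sqrt k\,\delta(u\eta_1+\eta_2).
\end{equation}
Put $\varphi(x)=\log x+1/x-1$, and define
\begin{gather*}
\Phi(H)=\log\det H+\Tr H^{-1}-2=\varphi(s^2)+\varphi(\delta^2)+u^2/s^2,\\
\cJ(H,\eta)=\begin{cases}\Phi(H)+\eta_1^2+\eta_2^2-1&\text{if }|\eta_1|\ge1,\\ \infty&\text{otherwise.}\end{cases}
\end{gather*}

\subsection{The rate function.}

\begin{lem}\label{lem:ldp}
The following hold uniformly on $\Omega$.
\begin{enumerate}
\item For each fixed closed set $F$ of pairs $(H,\eta)$ with $\inf_F\cJ<\infty$,
\[
\P_0\big((\widehat H,\eta)\in F\big)\le m^{-\inf_F\cJ+o(1)}+m^{-20}.
\]
\item Let $\Phi(H_*)\le10$ and $|\eta_*|\le1$. For each fixed neighborhood $O$ of $(H_*,(1,\eta_*))$,
\[
\P_0\big((\widehat H,\eta)\in O\big)\ge m^{-\Phi(H_*)-\eta_*^2-o(1)}.
\]
\end{enumerate}
\end{lem}

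\begin{proof}
Given a positive definite $H_*$, let $(\alpha,\alpha')$ be an orthonormal eigenbasis, with eigenvalues $x,x'$. Put $a=1-1/x$ and $a'=1-1/x'$. Then
\[
a\log x-\Lambda(a)=\varphi(x),\qquad\Phi(H_*)=\varphi(x)+\varphi(x').
\]
The quantities $(p/k)A_{k-1}$ and $(p/k)B_{k-1}$ are continuous functions of $\widehat H$, equal to $x$ and $x'$ at $H_*$.

\emph{Upper bound.} Fix $\eps>0$. By \eqref{eq:far}, \eqref{eq:moment} and Markov's inequality, $H_*$ has a neighborhood $O_1$ with
\[
\P_0(\widehat H\in O_1,\ \cR_k)\le m^{-\Phi(H_*)+\eps}.
\]
Given $\cF_{k-1}$, on $\cR_k$, apply Proposition \ref{prop:undo}(ii) and \eqref{eq:nu} to $\eta$. A small neighborhood of a point $\zeta$ has probability at most $m^{1-\zeta_1^2-\zeta_2^2+\eps}$ if $|\zeta_1|\ge1$, and at most $2e^{-\lambda^2}$ otherwise. This proves the bound locally, and hence on compact sets.

Next use \eqref{eq:moment} with $(a,a')=(\pm\frac12,0)$ and $(0,\pm\frac12)$, in both orderings of the standard basis. For every $D$ there is $K$ such that, on $\cR_k$ and outside an event of probability $m^{-D}$, we have $\Tr\widehat H\le K$ and $\det\widehat H\ge1/K$. Likewise $\|\eta\|\le K$. These conditions define a compact set, so part 1 follows.

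\emph{Lower bound.} Fix $\eps>0$. Let $\mathcal A$ be the event that $\|\widehat H-H_*\|\le\eps$ and $\|\Pi_{k-1,k+1}\bv_i\|\le1/8$ for all $j_0<i<k$. We claim that
\begin{equation}\label{eq:claim}
\P_0(\mathcal A\cap\cR_k)\ge m^{-\Phi(H_*)-o(1)}.
\end{equation}
Assume this for the moment. For $i\le j_0$ we have $k-i\ge\lambda_i^{14}$, so the bound $1/8$ holds for these indices on $\cR_k$ by \eqref{eq:regular}. Thus Proposition \ref{prop:undo}(iii) applies on $\mathcal A\cap\cR_k$. It shows that $\eta\in[1,1+\eps]\times[\eta_*,\eta_*+\eps]$ has conditional probability at least $m^{-\eta_*^2-O(\eps)}$. Letting $\eps\to0$ gives part 2.

We prove \eqref{eq:claim} by a change of measure on the near rows. First modify $\P_0$: at each near step where $\cR_j$ fails, draw $\bx_j$ with $\bv_j$-coordinate from $\nu_j$ and with an independent standard Gaussian component in $\bv_j^\perp$. The resulting law $\widetilde\P$ agrees with $\P_0$ on $\cR_k$, so $\widetilde\P(\cR_k^c)\le m^{-20}$. Under $\widetilde\P$, the conditional density $f_r$ of $\omega_r$ with respect to $\pi_r$ is always at most $1+\eps_m$, where $\eps_m=5m^{-\beta}$.

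Let $\pi_r'$ have density proportional to $e^{\Theta^0_r}$ with respect to $\pi_r$. This changes only the variances of $g,g'$, which become $(p+r)/(r+p/x)$ and $(p+r)/(r+p/x')$. Define $\Q$ by drawing $\omega_r$ from $\pi_r'$, independently of the past, and completing $\bx_j$ according to its conditional law under $\widetilde\P$. Where $f_r=0$, complete it by independent Gaussians. Then
\begin{equation}\label{eq:tilt}
\widetilde\P(\mathcal A)\ge\E_\Q\Big[\one_{\mathcal A}\prod_{r=1}^Rf_r(\omega_r)\frac{d\pi_r}{d\pi_r'}(\omega_r)\Big].
\end{equation}
We check that each of the following four statements holds with $\Q$-probability $1-o(1)$. Together with \eqref{eq:tilt} and $\Phi(H_*)\le10$, they imply \eqref{eq:claim}. By \eqref{eq:nu}, we may assume that $\xi_j\ge t_k$ at all near steps.

\smallskip
\emph{(1) $\prod_rf_r(\omega_r)\ge1/2$.} Since $\int(1-f_r)_+d\pi_r=\int(f_r-1)_+d\pi_r\le\eps_m$, the set $\{f_r<1-\sqrt{\eps_m}\}$ has $\pi_r$-measure at most $\sqrt{\eps_m}$. The densities $d\pi_r'/d\pi_r$ are bounded in $L^{1+c}(\pi_r)$ for some $c>0$, so this set has $\pi_r'$-measure at most $m^{-c'}$. Take a union bound over the $R=m^{o(1)}$ steps.

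\smallskip
\emph{(2) $\prod_rd\pi_r'/d\pi_r=m^{\Phi(H_*)+o(1)}$.} The sum $\sum_{r\le R}g_{k-r}^2/(p+r)$ has independent terms, variance $O(1/\lambda)$, and mean
\[
\sum_{r\le R}\frac1{r+p/x}=\log(xR/p)+o(1).
\]
The same holds for $g'$ and $x'$. Combine Chebyshev's inequality with the normalizing constant in Lemma \ref{lem:mgf}.

\smallskip
\emph{(3) $\widehat H=H_*+o(1)$.} By \eqref{eq:Delta}, $\sum_r\Delta_r=o(1)$. With \eqref{eq:rec}, \eqref{eq:far} and the computation in (2), this gives
\[
(p/k)A_{k-1}=x+o(1),\qquad(p/k)B_{k-1}=x'+o(1).
\]
Since $\sum_r|(r+p/x)^{-1}-(r+p/x')^{-1}|=O(1)$, Kolmogorov's maximal inequality also gives $B_j/A_j\le C$ for $j_0\le j<k$.

To treat $D_j$, we use de la Pe\~na's inequality \cite{dlP}: adapted, conditionally symmetric variables $d_j$ satisfy $\P(|\sum d_j|\ge t,\ \sum d_j^2\le v)\le2e^{-t^2/(2v)}$. In particular,
\begin{equation}\label{eq:dlp}
\Q\Big(\Big|\sum d_j\Big|\ge\lambda^{-1/8},\ \sum d_j^2\le\lambda^{-1/2}\Big)\le2\exp(-\lambda^{1/4}/2).
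\end{equation}
The increments of $D_j$ are odd in $g_j'$, hence conditionally symmetric. Their squares sum to at most $C\sum_jg_j^2g_j'^2T_j^{-4}\one_{\xi_j\ge t_k}$, which has mean $O(1/\lambda)$. Since $D_{j_0}=O(1/\lambda)$, we conclude from \eqref{eq:dlp} that $D_{k-1}=o(1)$.

\smallskip
\emph{(4) $\|\Pi_{k-1,k+1}\bv_i\|=o(1)$ for all $j_0<i<k$.} We have $\bv_i\in E_{i-1,k-1}$, so $\bv_i\perp\bw_{i-1}(\alpha)$. By \eqref{eq:w},
\[
\sqrt{p/k}\,\ip{\bv_i,\bw_{k-1}(\alpha)}=-\sum_{j=i}^{k-1}\sqrt{p/k}\ \frac{\ip{\bx_j,\bw_{j-1}(\alpha)}}{T_j}\,\ip{\bv_i,\bq_j},
\]
and likewise for $\alpha'$. The $j$th term is a function of the past and of $\omega_r$ that is odd in $(g_j,g_j')$, so it is conditionally symmetric. The $\bq_j$ are orthonormal and the matrices $H_j$ increase. Hence the squares of the terms sum to at most
\[
\|\widehat H\|\max_{j_0<j<k}\frac{g_j^2+g_j'^2}{T_j^2},
\]
which is $O(\lambda^{-1}\log R)$ with probability $1-o(1)$. By \eqref{eq:dlp} and a union bound, all $2R$ sums are at most $\lambda^{-1/8}$ in modulus. The vectors $\sqrt{p/k}\,\bw_{k-1}(\alpha)$ and $\sqrt{p/k}\,\bw_{k-1}(\alpha')$ form a basis of $E_{k-1,k+1}$, and by (3) their Gram matrix tends to $\mathrm{diag}(x,x')$. This proves (4).
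\end{proof}

\subsection{The variational problem.}

\begin{lem}\label{lem:var}
Let $x>2$, and let $\sigma$ and $a=a(x)$ be as in \eqref{eq:I}. The minimum of $\cJ$ subject to $\delta^2(u\eta_1+\eta_2)^2\ge ax$ is $I(x)+a$. It is attained at a point with $\eta_1=1$ and $|\eta_2|\le1$.
\end{lem}

\begin{proof}
We minimize $\cJ-a\log\big(\delta^2(u\eta_1+\eta_2)^2\big)$ without the constraint. The optimal $s$ and $\delta$ satisfy $s^2=1+u^2$ and $\delta^2=1/(1-a)=\sigma^{-2}$. Up to a constant, what remains is
\[
\log(1+u^2)+\eta_1^2+\eta_2^2-2a\log|u\eta_1+\eta_2|,\qquad|\eta_1|\ge1.
\]
Replacing the variables by their absolute values does not increase this expression. Its derivative in $\eta_1$ is then at least $2\eta_1-2a/\eta_1>0$, so we may take $\eta_1=1$.

On the half-plane $u+\eta_2>0$, the expression tends to $+\infty$ at the boundary and at infinity, because $a<1$ and $(u+\eta_2)^2\le(1+u^2)(1+\eta_2^2)$. A minimizer therefore solves
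\[
\eta_2=\frac{u}{1+u^2}=\frac{a}{u+\eta_2}.
\]
These equations force $u>0$ and $a=1-(1+u^2)^{-2}$. Thus $1+u^2=1/\sigma$ and $\eta_2^2=\sigma(1-\sigma)$. At this point
\[
\delta^2(u+\eta_2)^2=\frac{(1-\sigma^2)(1+\sigma)}{\sigma^3}=ax,\qquad\cJ=\sigma-1-3\log\sigma=I(x)+a.
\]
The unconstrained minimizer meets the constraint with equality, so it also solves the constrained problem.
\end{proof}

\subsection{Proof of Proposition \ref{prop:row}(b)--(d).}

If $s^2\eta_1^2\ge\kappa$, then $\cJ\ge\log s^2-1+\log\eta_1^2\ge\log\kappa-1>1.7$. So (b) follows from \eqref{eq:U} and Lemma \ref{lem:ldp}.

Lemmas \ref{lem:ldp} and \ref{lem:var} show that on $\Omega$, for fixed $x>2$ with $I(x)\le3$,
\begin{equation}\label{eq:entry}
\P_0\big(U_{k,k+1}^2\ge a(x)xk\big)=m^{-I(x)-a(x)+o(1)}.
\end{equation}
For the lower bound we have increased $\delta$ slightly at the minimizer, so that the constraint holds on a neighborhood.

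Let $\P'=\P(\,\cdot\mid\cG_{j_0})$. With probability at least $1-Cm^{-7}$ we have $\P'(\Omega^c)\le m^{-20}$, and we work on this event. Since $\cG_{j_0}\subset\cF_{j_0}$, the estimate \eqref{eq:entry} then holds for $\P'$. By \eqref{eq:fresh}, under $\P'$ we can write
\[
U_{k,k+1}^2/k=X_kZ^2/p,\qquad\text{with $Z$ independent of $X_k$.}
\]
The event in \eqref{eq:entry} contains $\{X_k\ge x\}\cap\{Z^2\ge a(x)p\}$, and $\P(Z^2\ge a(x)p)=m^{-a(x)+o(1)}$. Hence
\[
\P'(X_k\ge x)\le m^{-I(x)+o(1)}.
\]
This is trivial for $x\le2$. Taking expectations proves (c).

For (d), fix $x<\kappa$ and choose $x_0$ with $\max(x,2)<x_0<\kappa$. Put $y=a(x_0)x_0$ and $J=I(x_0)+a(x_0)<2$. The derivative of $I(z)+y/z$ with respect to $\log z$ is $a(z)-y/z$, which is strictly increasing and vanishes at $x_0$. So this function has a unique minimum, equal to $J$, at $x_0$. Let $0<\eps<x_0-x$. By \eqref{eq:grid} applied under $\P'$, there is $c'>0$ such that
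\[
\P'\big(|X_k-x_0|\ge\eps,\ X_kZ^2\ge py\big)\le m^{-J-c'}.
\]
Subtracting this from \eqref{eq:entry} at $x_0$ gives
\[
m^{-J-o(1)}\le\P'\big(|X_k-x_0|<\eps,\ X_kZ^2\ge py\big)\le\P'(X_k\ge x)\,m^{-y/(x_0+\eps)}.
\]
Therefore $\P'(X_k\ge x)\ge m^{-I(x_0)-O(\eps)}$. Since $I(x_0)<1$, a small enough $\eps$ proves (d). This completes the proof of Proposition \ref{prop:row}, and with it the proof of Theorem \ref{thm:main}. \qed

\end{document}
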